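\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{dfn}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\an}{^{\mathrm{an}}}
\newcommand{\h}{^{\mathrm h}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cha}{\operatorname{char}}

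\title[Zero-cycles on rational surfaces over semi-global fields]{Local-global principles for zero-cycles on rational surfaces over semi-global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\thanks{\textit{Mathematics Subject Classification} (2020): Primary 14C25, 14G12, 14J26; Secondary 14G22, 14M22.
\textit{Key words and phrases.} Zero-cycles, local-global principles, semi-global fields, universal torsors, cubic surfaces.}

\begin{abstract}
We prove the semi-global analogues of the conjectures of Colliot-Th\'el\`ene and Sansuc on zero-cycles on geometrically rational surfaces. The base is the function field of a curve over any complete discretely valued field of characteristic zero. In particular, a smooth cubic surface over such a field has a rational point if and only if one of its universal torsors is everywhere locally soluble. For rationally connected varieties of any dimension, we determine which families of local zero-cycles are global. A cubic threefold shows that from dimension three on, the answer is no longer cohomological.
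\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective geometrically rational surface over a number field, with N\'eron--Severi torus $S$. Colliot-Th\'el\`ene and Sansuc \cite{CS81} conjectured that the zero-cycles on $X$ are determined by local data and the Galois cohomology of $S$. One of their conjectures predicts when $X$ has a zero-cycle of degree one. Another places the group $A_0(X)$ of classes of degree zero in a local-global exact sequence that begins with the Tate--Shafarevich group of $S$. Salberger \cite{Sal88} treated conic bundles, and some quartic del Pezzo surfaces over $\mathbb Q$ are treated in \cite{CSk26}. For global function fields, see \cite{TX26}.

This paper concerns the same questions over a \emph{semi-global} field $F$, the function field of a curve over a complete discretely valued field. Examples are $\mathbb Q_p(z)$ and $\CC((t))(z)$. Work on local-global principles over these fields has centered on homogeneous spaces of linear algebraic groups \cite{HHK09,CPS12,HHK15,Meh19,GP}. Colliot-Th\'el\`ene, Harbater, Hartmann, Krashen, Parimala and Suresh \cite{CHHKPS} deduced a local-global principle for zero-cycles of degree one from one for rational points over all finite extensions of $F$. That hypothesis can fail, even for torsors under tori \cite{CPS16}. Our main results need neither this hypothesis nor a group action. We assume that $F$ has characteristic zero, and we allow any residue field. The overfields are the completions $F_x$ of $F$ at the points $x$ of the Berkovich curve.

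For a rationally connected variety $X$ over $F$, we show that a family of classes in the groups $\CH_0(X_{F_x})$ comes from a zero-cycle on $X$ exactly when it is locally constant in $x$ (Theorem~\ref{RC}). For a geometrically rational surface we obtain the analogues of both conjectures (Theorem~\ref{surface}, Corollary~\ref{CS}). Namely, universal torsors give the only obstruction to a zero-cycle of degree one, and if such a cycle exists then the sequence
\[0\to\Sha(F,S)\to A_0(X)\to\prod_xA_0(X_{F_x})\to\Bigl(\prod_xH^1(F_x,S)\Bigr)\Big/H^1(F,S)\]
is exact. By theorems of Coray and of Alexeev--Schreieder, it follows that a del Pezzo surface of degree at least three has a rational point as soon as one of its universal torsors is everywhere locally soluble. Discrete valuations suffice here if the residue characteristic is not $2$ or $3$ (Theorem~\ref{points}). We also extend the result of \cite[Section~3.3]{CHHKPS} on discrete valuations from certain torsors to arbitrary varieties over $F$ (Corollary~\ref{liang}).

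The restriction to surfaces in the cohomological statements is necessary. We give a smooth cubic threefold with no zero-cycle of degree one, on which a single global \'etale cohomology class is everywhere locally the class of a rational point (Theorem~\ref{threefold}). We prove nothing over number fields, and for conic bundles and del Pezzo surfaces of degree two we obtain zero-cycles rather than rational points.

The method is to join local solutions across an annulus by running through a very free rational curve at high speed. The remaining error is removed by a contraction argument. This combines the factorization technique of Harbater--Hartmann--Krashen \cite{HHK09}, in the Berkovich form due to Mehmeti \cite{Meh19}, with Koll\'ar's results on rational curves over large fields and his use of symmetric powers \cite{Kol04}. Deformations of curves have been applied to homogeneous spaces over semi-global fields in \cite{GP,BS26}. For surfaces, the required rational curves come from the $K$-theoretic work of Bloch \cite{Blo81} and Colliot-Th\'el\`ene \cite{Col83}. The threefold is a twist of an example of Madore \cite{Mad08}.

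Section~\ref{patching} contains the tools: patching for rational points (Subsection~\ref{sub points}), patching for zero-cycles (Subsection~\ref{sub cycles}), and a comparison of valuations (Subsection~\ref{sub val}). Section~\ref{LGP} applies them to rationally connected varieties (Subsection~\ref{sub RC}), to surfaces (Subsection~\ref{sub surf}), and to discrete valuations (Subsection~\ref{sub dvr}). The threefold appears in Subsection~\ref{sub ex}.

\section{Patching results}\label{patching}

We use standard facts about Berkovich curves, for which we refer to \cite{Ber90,Duc,Meh19}. Rationally connected varieties are understood to be smooth, projective and geometrically rationally connected.

\begin{notation}\label{notn}
Let $K$ be a complete discretely valued field of characteristic zero, with residue field $k$. Let $C$ be a smooth projective geometrically connected $K$-curve, and let $F=K(C)$. Then $F$ is also the field of meromorphic functions on the compact space $C\an$. For a connected affinoid domain $W\subset C\an$, let $\M(W)$ be the fraction field of $\OO(W)$.

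Each $x\in C\an$ defines a rank one valuation on $F$. At a rigid point this is the order of vanishing, and at any other point it extends the valuation of $K$. Write $F_x\h$ and $F_x$ for the henselization and the completion, and $\M_x$ for the field of germs of meromorphic functions at $x$. We call $x$ \emph{divisorial} if it is rigid or of type~2. Its valuation is then discrete.
\end{notation}

The fields $F_x\h\subset\M_x$ are henselian with completion $F_x$. Hence a variety over either of them has a rational point if it has an $F_x$-point \cite{MB12}. We call this fact \emph{approximation}. It implies that Chow groups of zero-cycles inject under the extension $F_x/\M_x$. A point over $\M_x$ is defined over $\M(W)$ for some connected affinoid neighborhood $W$ of $x$.

The fields $\M_x$ and $\M(W)$ are fraction fields of domains that are henselian along a nonzero ideal. So they are large \cite{Pop10}. We will use the following result \cite[Theorem~23]{Kol04}: if $Y$ is rationally connected over a large field and $y,y'$ are $R$-equivalent rational points, then there is a very free morphism $\varphi:\PP^1\to Y$ with $\varphi(0)=y$ and $\varphi(\infty)=y'$. (When $y=y'$, apply it to $Y\times\PP^1$.) Evaluation at $0$ and $\infty$ is a morphism $\operatorname{Hom}(\PP^1,Y)\to Y\times Y$, and it is smooth at such a $\varphi$.

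\begin{dfn}
A \emph{system of patches} is a finite cover of $C\an$ by connected affinoid domains $V$, none of them a point, such that distinct members meet only in a finite set $\Sigma$ of points of type~3. Each $V$ comes with a connected affinoid neighborhood $V^\sharp$, and we put $F_V=\M(V^\sharp)$. Each $x\in\Sigma$ lies in exactly two patches, which we call $V_x^-$ and $V_x^+$.
\end{dfn}

Every open cover of $C\an$ is refined by such a cover \cite[Section~2]{Meh19}. So if the interiors of some connected affinoids cover $C\an$, there is a system of patches with each $V^\sharp$ among them.

\subsection{Patching rational points}\label{sub points}

We start with a form of the implicit function theorem that allows poles.

\begin{lemma}\label{converge}
Let $W$ be a connected affinoid domain, $R=\OO(W)$ and $L=\M(W)$. Let $U$ be an affine $L$-variety, let $a:U\to\A^n$ be \'etale, and let $y\in U(L)$ lie over $0$. After dividing $a$ by a suitable nonzero element of $R$, the formal inverse $s\in U(L[[a]])$ of $a$ at $y$ lies in $U(R\langle a\rangle\otimes_RL)$.
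\end{lemma}

\begin{proof}
Embed $U$ in an affine space with coordinates $(a,b)$, so that $y$ is the origin. Since $a$ is \'etale, $U$ satisfies equations $b=\Lambda a+Q(a,b)$, where $\Lambda$ is linear and $Q$ has no terms of degree less than two. Choose a nonzero $d\in R$ of norm less than one, such that the coefficients of $d\Lambda$ and $dQ$ lie in $R$ and have norm less than one. Put $a=d^2a'$ and $b=db'$. The equations become $b'=d\Lambda a'+d^{-1}Q(d^2a',db')$. The right side is a contraction in $b'$ on the unit ball over $R\langle a'\rangle$. Its fixed point vanishes at $a'=0$, so it is the formal solution.
\end{proof}

Thus $s(\alpha)\in U(\M(W'))$ is defined for every connected affinoid $W'\subset W$ and every $\alpha\in\OO(W')^n$ of norm at most one. If the data are given over $\M_x$ with $x$ of type~3, then $d$ is invertible near $x$. In that case no rescaling is needed: the series converge for $|a|\le\varepsilon$ on a neighborhood of $x$, for some $\varepsilon>0$.

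\begin{prop}\label{glue}
Let $Y$ be a rationally connected $F$-variety with a dense open subset $Y^\circ$, and fix a system of patches. Let $y_V\in Y^\circ(F_V)$ be given for each $V$. Suppose that $y_{V_x^-}$ and $y_{V_x^+}$ are $R$-equivalent on $Y$ over $\M_x$ for every $x\in\Sigma$. Then there is a point $y\in Y^\circ(F)$ that is $R$-equivalent to $y_V$ over $F_x$ whenever $x\in V$.
\end{prop}

\begin{proof}
Let $n=\dim Y$. We first choose charts. For each $V$, take a very free curve over $F_V$ that sends both $0$ and $\infty$ to $y_V$. In the scheme of curves sending $0$ to $y_V$, choose an affine locally closed subvariety $U_V$ through this curve, which is \'etale over $Y^\circ$ under evaluation at $\infty$. Over any field, each point of $U_V$ maps to a point that is $R$-equivalent to $y_V$. Choose \'etale coordinates on $U_V$, scaled as in Lemma~\ref{converge} for $W=V^\sharp$. Let $s_V$ be their inverse, followed by the map to $Y^\circ$.

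Let $x\in\Sigma$, and use the subscripts $\pm$ for $V_x^\pm$. Take a very free curve $\varphi$ over $\M_x$ from $y_-$ to $y_+$. The scheme
\[\operatorname{Hom}(\PP^1,Y)\times_{Y\times Y}(U_-\times U_+)\]
is smooth over $U_-\times U_+$ at the point given by $\varphi$. Choose an affine subvariety $H$ through this point that is \'etale over $U_-\times U_+$. Its formal inverse is a family of curves $\Phi_x(a,b)$ that sends $0$ to $s_-(a)$ and $\infty$ to $s_+(b)$. Since $U_\pm\to Y$ is \'etale, there are vectors of power series $P_x,Q_x$ with
\begin{equation}\label{ends}
\begin{aligned}
\Phi_x(a,b)(u)&=s_-\bigl(a+uP_x(a,b,u)\bigr),\\
\Phi_x(a,b)(1/u)&=s_+\bigl(b+uQ_x(a,b,u)\bigr).
\end{aligned}
\end{equation}
These series arise from the formal inverses of the \'etale maps $(H\times\A^1)\times_YU_\pm\to\A^{2n+1}$. So for some $0<\varepsilon\le1$ they converge near $x$ when $|a|,|b|,|u|\le\varepsilon$, and \eqref{ends} holds there.

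Next we choose annuli. A point $x\in\Sigma$ has two branches. Take $g\in F^\times$ with $|g(x)|\notin|K^\times|^{\mathbb Q}$. After inverting $g$ if necessary, $|g|$ decreases along the branch in $V_x^-$ and increases along the other. Let $A_x$ be the component containing $x$ of $\{r_-\le|g|\le r_+\}$, where $r_-<|g(x)|<r_+$ and $r_\pm\notin|K^\times|^{\mathbb Q}$. Take $r_\pm$ close to $|g(x)|$. Then the $A_x$ are disjoint, $A_x$ lies in both neighborhoods $(V_x^\pm)^\sharp$, and the above series converge on it. Its boundary consists of two points $x^\pm\in V_x^\pm$ of type~3. For suitable $e\ge1$ and $c\in K^\times$, the unit $w_x=g^e/c$ on $A_x$ satisfies
\[|w_x(x^-)|<1<|w_x(x^+)|.\]
Let $V'$ be the connected affinoid obtained from $V$ by removing the interiors of the $A_x$. The sets $V'$ and $A_x$ cover $C\an$, and they meet only at the points $x^\pm$.

Consider the $K$-Banach spaces
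\[B=\prod_V\OO(V')^n\times\prod_{x\in\Sigma}\OO(A_x)^{2n},\qquad B'=\prod_{x\in\Sigma}F_{x^-}^n\times F_{x^+}^n.\]
Write elements of $B$ as $(\alpha_V,a_x,b_x)$. Let $\lambda:B\to B'$ have the components $\alpha_{V_x^-}-a_x$ at $x^-$ and $\alpha_{V_x^+}-b_x$ at $x^+$. This map is a direct sum over the patches. The summand for $V$ is the \v Cech differential for the union of $V'$ with the adjacent $A_x$. That union is a compact analytic domain inside $V^\sharp$, so it is affinoid. By Tate's acyclicity theorem, $\lambda$ is surjective. As $K$ is discretely valued, $\lambda$ has a continuous linear section $\sigma$.

For large $m$, define a map $N_m$ from the $\varepsilon$-ball of $B$ to $B'$, with components
\[w_x^mP_x(a_x,b_x,w_x^m)\ \text{ at }x^-,\qquad w_x^{-m}Q_x(a_x,b_x,w_x^{-m})\ \text{ at }x^+.\]
Both the supremum and the Lipschitz constant of $N_m$ tend to zero as $m\to\infty$. So for large $m$, the map $N_m\circ\sigma$ is a contraction of a small ball in $B'$. Let $\xi$ be its fixed point, and put $(\alpha_V,a_x,b_x)=\sigma(\xi)$. The maps $\lambda$ and $N_m$ agree on this element.

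By \eqref{ends}, the points
\[s_V(\alpha_V)\in Y^\circ(\M(V')),\qquad\Phi_x(a_x,b_x)(w_x^m)\in Y(\M(A_x))\]
therefore agree at all the points $x^\pm$. The ratios of their projective coordinates glue to meromorphic functions on $C\an$. This gives $y\in Y^\circ(F)$. Over $\M(V')$, the point $y$ is $R$-equivalent to $y_V$ by the choice of $U_V$. Over $\M(A_x)$, it lies on a rational curve through $s_-(a_x)$ and $s_+(b_x)$, so it is $R$-equivalent to both $y_-$ and $y_+$.
\end{proof}

\subsection{Patching zero-cycles}\label{sub cycles}

Let $X$ be a smooth projective geometrically connected variety of positive dimension over a field $E$ of characteristic zero. Effective zero-cycles of degree $n$ are the $E$-points of $\Sym^nX$. A \emph{path} from $z$ to $z'$ is a morphism $\gamma:\PP^1\to\Sym^nX$ with $\gamma(0)=z$ and $\gamma(\infty)=z'$. The fibers of a nonconstant rational function on a curve in $X$ form a path, and paths can be added. Hence effective cycles $z,z'$ are rationally equivalent if and only if there is a path from $z+w$ to $z'+w$ for some effective $w$.

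Let $S$ be an $E$-torus and let $\tau$ be an $S$-torsor over $X$. We write products of $S$-torsors with $\otimes$. The torsor $\tau\boxtimes\dots\boxtimes\tau$ over $X^n$ descends to a torsor $\tau_n$ over $\Sym^nX$, because stabilizers act trivially on its fibers. Let $\tau(z)$ be the fiber of $\tau_n$ at $z$. Then $\tau(z+w)=\tau(z)\otimes\tau(w)$.

We have $H^1(\A^1_E,S)=H^1(E,S)$ and $S(\A^1_E)=S(E)$. So for a path $\gamma$ from $z$ to $z'$, the torsor $\gamma^*\tau_n$ is constant over $\PP^1\smallsetminus\{1\}$, and it determines an isomorphism $\tau(z)\to\tau(z')$. We call this the \emph{transport} along $\gamma$. It is compatible with sums of paths, and it is inverted by $u\mapsto1/u$. On isomorphism classes we get the usual homomorphism $\tau:\CH_0(X)\to H^1(E,S)$.

\begin{lemma}\label{ci}
Let $E_i/E$ be finitely many field extensions, and let $w_i$ be an effective zero-cycle on $X_{E_i}$. Then there is an effective zero-cycle $w$ on $X$ which, for each $i$, is joined by a path over $E_i$ to a cycle $w_i+w_i'$ with $w_i'$ effective.
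\end{lemma}

\begin{proof}
Fix a projective embedding of $X$, and let $r=\dim X$. For large $e$ and each $i$, there are forms $f_1,\dots,f_r$ of degree $e$ over $E_i$ that meet properly on $X$ in a cycle containing $w_i$. Let $w$ be the proper intersection of forms $f_1',\dots,f_r'$ of degree $e$ over $E$. The forms $f_j'+uf_j$ give the path.
\end{proof}

In particular, finitely many zero-cycles over extensions of $E$ become rationally equivalent to effective cycles after adding a single cycle defined over $E$.

\begin{prop}\label{cycles}
Let $X$ be a rationally connected $F$-variety. Let $S$ be an $F$-torus, $\tau$ an $S$-torsor over $X$, and $\beta$ an $S$-torsor over $F$. Fix a system of patches, and suppose given:
\begin{itemize}
\item for each $V$, an effective zero-cycle $z_V$ of degree $d$ over $F_V$, and an isomorphism $\iota_V:\tau(z_V)\to\beta$ over $F_V$;
\item for each $x\in\Sigma$, an effective zero-cycle $w_x$ over $\M_x$, and a path from $z_{V_x^-}+w_x$ to $z_{V_x^+}+w_x$ with transport $(\iota_{V_x^+}^{-1}\circ\iota_{V_x^-})\otimes1$.
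\end{itemize}
Then there is a zero-cycle $z$ of degree $d$ on $X$ with $\tau(z)=[\beta]$ in $H^1(F,S)$, which is rationally equivalent to $z_V$ over $F_x$ whenever $x\in V$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{ci} to the $w_x$, obtaining a cycle $w$ over $F$. Over $\M_x$, move $w$ to $w_x+w_x'$, follow the given path, and move back to $w$. This joins $z_{V_x^-}+w$ to $z_{V_x^+}+w$ by three paths, with total transport $(\iota_{V_x^+}^{-1}\circ\iota_{V_x^-})\otimes1$.

Let $n=d+\deg w$. Let $Z\subset\Sym^n(X\times\A^1)$ be the smooth open set of reduced cycles, with its projection $\pi:Z\to\Sym^nX$. Let $Y^\circ$ be the total space of the torsor $\pi^*\tau_n\otimes\tau(w)^{-1}\otimes\beta^{-1}$ over $Z$, and let $Y$ be a smooth projective compactification. Geometrically, $Y$ is birational to $Z\times S$, so it is rationally connected.

The rational points of $Z$ over a cycle $\sum e_i[p_i]$ correspond to tuples of separable monic polynomials of degrees $e_i$ over the residue fields of the $p_i$. So such lifts exist. Any two of them are joined by an open subset of a line in the fiber of $\pi$, and the torsor is constant there. Choose a lift of $z_V+w$. Together with $\iota_V$, it gives a point $y_V\in Y^\circ(F_V)$.

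A path $\gamma$ is given by a smooth projective curve $D$, possibly disconnected, with a map $D\to X$ and a finite map $D\to\PP^1$ of degree $n$. Pull back by $u\mapsto u^e$ for a sufficiently divisible $e$, and normalize. Then the fibers over $0$ and $\infty$ are \'etale. Choose a rational function on the new curve that restricts to a primitive element on each of these two fibers. It lifts $\gamma(u^e)$ to a rational map $\PP^1\dashrightarrow Z$ that is defined at $0$ and $\infty$. Along this map the torsor is constant away from $u^e=1$, with the same transport as $\gamma$. Combining this with the previous paragraph, two rational points of $Y^\circ$ over the ends of $\gamma$ are $R$-equivalent if they correspond under transport.

Hence $y_{V_x^-}$ and $y_{V_x^+}$ are $R$-equivalent over $\M_x$. Let $y\in Y^\circ(F)$ be given by Proposition~\ref{glue}, and write its image in $\Sym^nX$ as $z+w$. Then $\tau(z)=[\beta]$ by the definition of $Y^\circ$. The closure of the universal cycle is a correspondence from $Y$ to $X$, so $R$-equivalent points of $Y^\circ$ give rationally equivalent cycles. This proves the last assertion.
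\end{proof}

\subsection{Comparison of valuations}\label{sub val}

The next result concerns arbitrary varieties. For other comparisons between collections of overfields, see \cite{HHKP}.

\begin{prop}\label{compare}
Let $Z$ be an $F$-variety and let $\ell\ne\cha k$ be a prime. If $Z_{F_x}$ has a closed point of degree prime to $\ell$ for every divisorial $x$, then the same holds for every $x\in C\an$.
\end{prop}

\begin{proof}
Stratify $Z$ by smooth subvarieties, and replace it by the disjoint union of smooth compactifications of the strata. This does not change solubility over henselian fields. So we may assume that $Z$ is projective.

Call a valued field of characteristic zero \emph{special} if it is henselian, its residue characteristic is not $\ell$, and its absolute Galois group is pro-$\ell$. Over a special field, a zero-cycle of degree prime to $\ell$ yields a rational point. Special fields are tame, and they are closed under ultraproducts. So Kuhlmann's theorem \cite[Theorem~1.4]{Kuh16} applies: in an extension of special fields, the smaller valued field is existentially closed if its ordered value group and its residue field are. By a \emph{special closure} of a valued field we mean the fixed field of an $\ell$-Sylow subgroup of the Galois group of its henselization. It embeds in every special extension.

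Let $x$ be non-divisorial, and let $(E,v)$ be a special closure of $F$ at $x$. We must show that $Z(E)\ne\varnothing$. The algebraic closure $K'$ of $K$ in $E$ is special. Hence its residue field is perfect, and $vK'$ is divisible by every prime other than $\ell$. The residue field $\kappa$ of $E$ is algebraic over $k$. By Hensel's lemma, $K'$ has residue field $\kappa$ and $vE/vK'$ is torsion-free.

Suppose that $x$ is not of type~3. Then $vE=vK'$. So $K'$ is existentially closed in $E$, and $E$ embeds over $K'$ in an ultrapower $E^*$ of $K'$. Extend $Z$ to a projective scheme over $C$. By the hypothesis at rigid points, each closed fiber has a closed point of degree prime to $\ell$. Thus the fiber over each point of $C(K')$ has a $K'$-point, and so $Z(E^*)\ne\varnothing$. The value group and residue field of $E^*$ are ultrapowers of those of $E$. Hence $E$ is existentially closed in $E^*$, and $Z(E)\ne\varnothing$.

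Now suppose that $x$ is of type~3. Then $vE$ is a free $\Z_{(\ell)}$-module of rank two, so $vE=vK'\oplus\Z_{(\ell)}v(g)$ for some $g\in E$. A tame field has no proper immediate algebraic extension, so $E$ is a special closure of $K'(g)$. For $\rho\in vK'$, give $K'(g)$ the valuation with values in the lexicographic product $vK'\times\Z$ for which $g$ has value $(\rho,1)$. Let $E_\rho$ be a special closure. Its residue field is $\kappa$, and its value group is $vK'\oplus\Z_{(\ell)}(\rho,1)$. Let $E^*$ be a nonprincipal ultraproduct of the $E_\rho$ along a sequence $\rho\to v(g)$ in $\mathbb R$. Its valuation induces $v$ on $K'(g)$, so $E$ embeds in $E^*$ over $K'(g)$.

The field $FK'(g)$ is finite over $K'(g)$, so its embedding in $E^*$ comes from embeddings in almost all $E_\rho$. The field $E_\rho$ is henselian for the rank one coarsening of its valuation. This coarsening has residue field transcendental over $k$, so it restricts to a point of type~2 on $F$. The hypothesis and approximation give $Z(E_\rho)\ne\varnothing$, and hence $Z(E^*)\ne\varnothing$.

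It remains to see that $E$ is existentially closed in $E^*$. The residue field of $E^*$ is an ultrapower of $\kappa$. The quotient $vE^*/vE$ is torsion-free, so any subgroup that is finitely generated over $vE$ has the form $vE\oplus\Z^m$. A finite set of strict linear inequalities satisfied by the $m$ generators has a real solution. It then has a solution in $vE$, since $vE$ is dense in $\mathbb R$. So $vE$ is existentially closed in $vE^*$, and Kuhlmann's theorem applies.
\end{proof}

\section{Local-global principles for zero-cycles}\label{LGP}

We keep Notation~\ref{notn}. The \emph{index} of a variety is the greatest common divisor of the degrees of its closed points.

\subsection{Local-global principles for rationally connected varieties}\label{sub RC}

\begin{dfn}
A family $(z_x)\in\prod_{x\in C\an}\CH_0(X_{F_x})$ is \emph{locally constant} if every point of $C\an$ has a connected affinoid neighborhood $W$ with a zero-cycle over $\M(W)$ that induces $z_x$ for all $x\in W$.
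\end{dfn}

\begin{thm}\label{RC}
Let $X$ be a rationally connected $F$-variety.
\begin{enumerate}
\item[(a)] The image of $\CH_0(X)\to\prod_x\CH_0(X_{F_x})$ is the group of locally constant families.
\item[(b)] If $A_0(X_{F_x})=0$ for all $x$ of type~3, then the index of $X$ is the least common multiple of the indices of the $X_{F_x}$.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Global families are locally constant. Conversely, a locally constant family is induced by cycles $z_V$ on a system of patches. They have the same degree because $C\an$ is connected. After adding a global cycle, we may take them to be effective (Lemma~\ref{ci}). For $x\in\Sigma$, the two adjacent cycles are rationally equivalent over $F_x$, and hence over $\M_x$ by approximation. Now apply Proposition~\ref{cycles} with $S=1$.

(b) The local indices divide the index of $X$. Let $d$ be their least common multiple. By approximation, there is a system of patches carrying cycles $z_V$ of degree $d$. By hypothesis they agree over $F_x$ for $x\in\Sigma$. As in (a), we obtain a global cycle of degree $d$.
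\end{proof}

\subsection{Local-global principles for rational surfaces}\label{sub surf}

Let $X$ be a smooth projective geometrically rational surface over a field $E$ of characteristic zero. Its N\'eron--Severi torus $S$ has character group $\Pic\bar X$. An $S$-torsor $\tau$ over $X$ is \emph{universal} if, over $\bar E$, each character pushes it out to the corresponding line bundle. Universal torsors exist if $X$ has a zero-cycle of degree one, and they are permuted by twisting with $H^1(E,S)$; see \cite[Section~2]{CS87}.

\begin{lemma}\label{K2}
Suppose that $X$ has a zero-cycle of degree one, and let $\tau$ be a universal torsor.
\begin{enumerate}
\item[(a)] The map $\tau:A_0(X)\to H^1(E,S)$ is injective.
\item[(b)] Let $z,z'$ be effective zero-cycles of the same degree, and let $\iota:\tau(z)\to\tau(z')$ be an isomorphism. Then for some effective $w$ there is a path from $z+w$ to $z'+w$ with transport $\iota\otimes1$.
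\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Blo81}, $H^1(\bar X,\mathcal K_2)=\Pic\bar X\otimes\bar E^\times$. The intersection pairing identifies this group with $S(\bar E)$. There is an exact sequence (\cite{Blo81}, \cite[Proposition~3.6]{CR85})
\[H^1(X,\mathcal K_2)\to S(E)\to H^1\bigl(E,K_2\bar E(X)/K_2\bar E\bigr)\to A_0(X)\to H^1(E,S),\]
whose last map is $\tau$, up to sign \cite{CS81}. The middle group vanishes if $X$ has a rational point \cite[Theorem~B]{Col83}. By restriction and corestriction, it vanishes under our hypothesis. This gives (a), which is due to Colliot-Th\'el\`ene. It also shows that the first map is onto.

By (a), there is a path as in (b) whose transport differs from $\iota\otimes1$ by an element of $S(E)$. So it suffices to show that each element of $S(E)$ is the transport along a closed path. A class in $H^1(X,\mathcal K_2)$ is represented by a smooth projective curve $D$, possibly disconnected, with a finite map $\varphi:D\to X$ and a rational function $f$ such that $\varphi_*\operatorname{div}f=0$. Writing constants as products of nonconstant functions, we may assume that $f:D\to\PP^1$ is finite. Its fibers form a closed path.

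We compute the transport along this path over $\bar E$, after applying a character $\OO(\Delta)$ of $S$. Take $\Delta$ in general position, and write $\varphi^*\Delta=\sum n_p[p]$. The induced line bundle on $\PP^1$ is $\OO(\sum n_p[f(p)])$. Its fibers at $0$ and $\infty$ are identified in such a way that the rational section $1$ has the same value in both. A trivializing section over $\PP^1\smallsetminus\{1\}$ is
\[\prod_p\Bigl(\frac{u-1}{u-f(p)}\Bigr)^{n_p}.\]
So the transport is $\prod_pf(p)^{n_p}$. This is the intersection product of $(D,f)$ with $\Delta$. Thus the transport is the image of $(D,f)$ in $S(E)$, and (b) follows.
\end{proof}

The following theorem determines the Chow group of zero-cycles from local data.

\begin{thm}\label{surface}
Let $X$ be a smooth projective geometrically rational surface over $F$, with a universal torsor $\tau$. Suppose that $X_{F_x}$ has a zero-cycle of degree one for every $x\in C\an$. Then a pair $(d,\beta)$ lies in the image of
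\[(\deg,\tau):\CH_0(X)\to\Z\times H^1(F,S)\]
if and only if it lies in the image of the corresponding map over every $F_x$.
\end{thm}

\begin{proof}
Suppose that the local conditions hold, and represent $\beta$ by a torsor. By approximation, over each $\M_x$ there is a zero-cycle of degree $d$ with class $\beta$. These data spread out to neighborhoods. So on some system of patches there are cycles $z_V$ of degree $d$ with class $\beta$ in $H^1(F_V,S)$.

We are free to change $(d,\beta)$ by the class of a global cycle. So by Lemma~\ref{ci} we may take the $z_V$ to be effective. Choose isomorphisms $\iota_V:\tau(z_V)\to\beta$. For $x\in\Sigma$, the surface $X$ has a zero-cycle of degree one over $\M_x$, again by approximation. Lemma~\ref{K2}(b) therefore provides the paths required in Proposition~\ref{cycles}. That proposition gives the global cycle.
\end{proof}

Let $\Sha(F,S)$ be the kernel of $H^1(F,S)\to\prod_xH^1(F_x,S)$.

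\begin{cor}\label{CS}
Let $X$ be a smooth projective geometrically rational surface over $F$.
\begin{enumerate}
\item[(a)] There is a zero-cycle of degree one on $X$ if and only if there are a universal torsor $\tau$ over $X$ and zero-cycles $z_x$ of degree one on all $X_{F_x}$ with $\tau(z_x)=0$.
\item[(b)] In that case the following sequence is exact:
\[0\to\Sha(F,S)\to A_0(X)\to\prod_xA_0(X_{F_x})\to\Bigl(\prod_xH^1(F_x,S)\Bigr)\Big/H^1(F,S).\]
\end{enumerate}
\end{cor}

\begin{proof}
If $z$ has degree one, a universal torsor exists and can be twisted so that $\tau(z)=0$. The converse is Theorem~\ref{surface} for $(d,\beta)=(1,0)$. This proves (a). By Lemma~\ref{K2}(a), the map $\tau$ is injective on $A_0(X)$ and on each $A_0(X_{F_x})$. By Theorem~\ref{surface}, it identifies $A_0(X)$ with the group of classes in $H^1(F,S)$ that lie in $\tau(A_0(X_{F_x}))$ for all $x$. This is (b).
\end{proof}

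\subsection{Local-global principles for discrete valuations}\label{sub dvr}

\begin{thm}\label{points}
Let $X$ be a smooth projective geometrically rational surface over $F$, with canonical class $\omega$. Suppose that some universal torsor $\mathcal T\to X$ satisfies one of the following:
\begin{enumerate}
\item[(i)] $\mathcal T(F_x)\ne\varnothing$ for all $x\in C\an$;
\item[(ii)] $\mathcal T(F_x)\ne\varnothing$ for all divisorial $x$, and $\cha k$ is zero or prime to $\gcd(\omega^2,12)$.
\end{enumerate}
Then $X$ has a zero-cycle of degree one. If $X$ is a del Pezzo surface of degree at least three, then $X(F)\ne\varnothing$.
\end{thm}

\begin{proof}
The image in $X$ of a zero-cycle on $\mathcal T$ has trivial class in $H^1(\,\cdot\,,S)$. So case (i) follows from Corollary~\ref{CS}(a).

In case (ii), let $d$ be the largest power of $\cha k$ that divides the index of $\mathcal T$, with $d=1$ if $\cha k=0$. By Proposition~\ref{compare}, the index of each $\mathcal T_{F_x}$ divides $d$. The index of $X$ divides both $\omega^2$ and $c_2(X)=12-\omega^2$, so it is prime to $d$. Hence every $X_{F_x}$ has index one. Theorem~\ref{surface} now gives a zero-cycle of degree $d$ on $X$, so $X$ has index one.

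A del Pezzo surface of index one has a rational point if its degree is at least four, by Coray \cite{Cor77}. The same holds in degree three by Alexeev and Schreieder \cite[Theorem~1.2]{AS26}, who build on work of Coray and Voisin.
\end{proof}

Conversely, any rational point lifts to some universal torsor. So, for example, a smooth cubic surface over the function field of a $p$-adic curve with $p\ne3$ has a rational point if and only if one of its universal torsors has a point in every completion at a discrete valuation. For $p=3$ the same is true with all the completions $F_x$.

The next statement was proved in \cite[Section~3.3]{CHHKPS} when $\cha k=0$ and $Z$ is a torsor under a reductive group with good reduction on a regular model of $F$.

\begin{cor}\label{liang}
Let $Z$ be an $F$-variety. Assume that over every finite extension of $F$, it satisfies the local-global principle for rational points with respect to discrete valuations. Let $\ell\ne\cha k$ be a prime. If the index of $Z_{F_x}$ is prime to $\ell$ for every divisorial $x$, then so is the index of $Z$.
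\end{cor}

\begin{proof}
Let $F'$ be the fixed field of an $\ell$-Sylow subgroup of the absolute Galois group of $F$. Let $E$ run over the finite subextensions of $F'/F$, with curves $C_E$. By Proposition~\ref{compare} and approximation, $Z$ has a point over the henselization of $F'$ at each point of the compact space $\varprojlim C_E\an$. Each such point is defined near the corresponding point of some $C_E\an$. By compactness, there is a single $E$ with $Z(E_x)\ne\varnothing$ for all $x\in C_E\an$. These fields include all completions of $E$ at discrete valuations, since each discrete valuation ring of $E$ contains that of $K$ \cite[Section~7]{HHK15}. So $Z(E)\ne\varnothing$, and $[E:F]$ is prime to $\ell$.
\end{proof}

\subsection{A counterexample in dimension three}\label{sub ex}

Let $K=\CC((t))$, and let $C$ be the Tate curve $\mathbb G_m\an/t^{3\Z}$, with multivalued coordinate $z$. Its skeleton $\Gamma$ is a circle. We use two cyclic \'etale covers of degree three.

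The first is $\mathbb G_m\an/t^{9\Z}\to C\an$, with function field $F(h^{1/3})$. It is a topological covering. So $h$ is a cube in every $\M_x$, and continuing $h^{1/3}$ around $\Gamma$ multiplies it by a primitive cube root of unity $\zeta$. The second is the cover $\mathbb G_m\an/t^{\Z}\to C\an$ induced by cubing. Its function field is $F(g^{1/3})$, where we choose $g$ so that $g/z$ is locally a cube.

\begin{thm}\label{threefold}
Let $X\subset\PP^4_F$ be the smooth cubic threefold
\[x_0^3+hx_1^3+tx_2^3+gx_3^3+tgx_4^3=0.\]
Then $X(F_x)\ne\varnothing$ for all $x\in C\an$. For each $n$, there is a class in $H^6(X,\mu_n^{\otimes3})$ whose restriction to each $X_{F_x}$ is the cycle class of every $F_x$-point. However, $X$ has index three.
\end{thm}

\begin{proof}
Local points exist because $h$ is locally a cube. Let $E$ be $F$ or $F_x$, so that $E$ has cohomological dimension at most two. The affine fourfold $\PP^4_E\smallsetminus X_E$ then has no cohomology with finite coefficients in degrees above six. So the Gysin map $H^6(X_E,\mu_n^{\otimes3})\to H^8(\PP^4_E,\mu_n^{\otimes4})$ is bijective. The class that corresponds to a rational point of $\PP^4$ has the stated property.

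Suppose that $X$ has a point $(x_0:\dots:x_4)$ over an extension $L/F$ of degree prime to three. Locally on $\Gamma$, put $\ell_j=x_0+\zeta^jh^{1/3}x_1$ for $j\in\Z/3$. At a point $x\in\Gamma$ of type~2, the residue field is $\CC(s)$, where $s$ is the reduction of a monomial in $t$ and $z$. Composing with the places $s=0$ and $s=\infty$ gives rank two valuations $x_+$ and $x_-$, one for each direction along $\Gamma$.

Let $\nu$ be one of these valuations, or a point of $\Gamma$ of type~3. Its residue field is $\CC$, and its value group is free on $\nu(t)$ and $\nu(z)$. The ramification indices $e(\nu')$ of its extensions $\nu'$ to $L$ add up to $[L:F]$. If $3\nmid e(\nu')$, then the values of $t,g,tg$ are distinct and nonzero modulo three. So among the five terms of the equation, exactly the first two have minimal value. Hence there is a unique $j(\nu')\in\Z/3$ with $\nu'(\ell_{j(\nu')})>\nu'(x_0)$. Put
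\[I(\nu)=\sum_{3\nmid e(\nu')}e(\nu')j(\nu')\in\Z/3.\]
Continuation around $\Gamma$ shifts every $j(\nu')$ by the same unit, and so it changes $I$ by $\pm[L:F]\ne0$. We get a contradiction by showing that $I$ is locally constant.

The preimage of $\Gamma$ in $C_L\an$ is a finite graph. Subdivide it at finitely many points of type~2 so that, on each open edge, the local degree is constant and the functions $\log|x_i|$ and $\log|\ell_j|$ are linear or identically $-\infty$. Then $I$ is constant on the points of type~3 on either side of $x$, near $x$, with values $I(x_\pm)$. It remains to show that $I(x_+)=I(x_-)$.

We compare the contributions of each point $y$ over $x$. Let $D$ be its residue curve, and let $e$ be its ramification index. The refinement of $y$ at a zero or pole $p\in D$ of $s$ has ramification index $e\,|\ord_ps|$. Both contributions vanish if $3\mid e$. They also vanish if neither $x_0^3$ nor $hx_1^3$ has minimal value at $y$, since then no refinement has ramification index prime to three.

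In the remaining case, scale the coordinates so that this minimal value is zero. The monomials $t,z,tz$ are pairwise independent modulo cubes, so at most one has value divisible by three at $y$. The equation thus reduces to
\[\bar\ell_0\bar\ell_1\bar\ell_2=s^cb^3,\qquad b\in\CC(D),\quad3\nmid c.\]
If $b=0$, exactly one $\bar\ell_j$ vanishes, and both contributions equal $ej\deg s$. Suppose that $b\ne0$. At each $p\in D$, two of the $\bar\ell_j$ have the same order. The order of the third exceeds it by a nonnegative integer congruent to $c\ord_ps$ modulo three. Let $j_p$ be the index of that third factor. Then
\[\ord_p(\bar\ell_1/\bar\ell_2)\equiv c\,j_p\ord_ps\pmod3.\]
A principal divisor has degree zero, so $\sum_pj_p\ord_ps\equiv0\pmod 3$. This says that the two contributions of $y$ agree.
\end{proof}

The hyperplane section $x_4=0$ is a smooth cubic surface with points over all $F_x$ and no zero-cycle of degree one. So the conditions on universal torsors in Corollary~\ref{CS} and Theorem~\ref{points} cannot be replaced by local solubility of the surface.

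\end{document}
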